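\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ep}{\varepsilon}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\flt}{\operatorname{flat}}

\title[Liouville theorems for periodic variational problems]{Liouville theorems for periodic variational problems with a continuous symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moser and Struwe proved that linearly growing entire minimizers of a periodic integrand $F(x,\nabla u)$ are plane-like, and asked whether this remains true when the integrand depends periodically on $u$. We give a positive answer in every dimension for integrands $F(u,\nabla u)$. In fact every entire solution with linear growth, minimizing or not, has oscillation at most one period or is one-dimensional. More generally, if $F(x,u,\nabla u)$ is invariant in a single horizontal direction, then an entire solution with bounded gradient either has oscillation at most one in that direction or is a leaf of a plane-like minimal foliation. The proofs rest on a large scale weak Harnack inequality, which also gives a large scale Lipschitz estimate.
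\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the energy
\begin{equation}\label{e.energy}
\J(u,U):=\int_U F(x,u,\nabla u)\,dx,\qquad U\subset\R^d,\quad d\ge2.
\end{equation}
The integrand $F(x,u,p)$ is smooth, $\Z^{d+1}$-periodic in $(x,u)$, and satisfies $F_{pp}>0$. The graph of $u$ is an interface in a periodic medium that fills $\R^{d+1}$. Basic examples are $F=\frac12|p|^2+V(x,u)$ and the area of a graph in a periodic Riemannian metric. By a \emph{solution} we mean a $C^2$ solution of
\begin{equation}\label{e.EL}
\nabla\cdot F_p(x,u,\nabla u)=F_u(x,u,\nabla u),
\end{equation}
and by an \emph{entire minimizer} a function on $\R^d$ that minimizes $\J$ under compactly supported perturbations. Some of our results use Moser's growth conditions
\begin{equation}\label{e.M}\tag{M}
\begin{gathered}
\Lambda^{-1}\mathrm{Id}\le F_{pp}\le\Lambda\,\mathrm{Id},\qquad |F_{pu}|+|F_{px}|\le\Lambda(1+|p|),\\
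|F_{uu}|+|F_{ux}|+|F_{xx}|\le\Lambda(1+|p|^2).
\end{gathered}
\end{equation}

A function $u$ is \emph{plane-like} if $u(x)-q\cdot x$ is bounded for some $q\in\R^d$. It has \emph{no self-intersections} if its translates $u(\cdot+k)-m$, $(k,m)\in\Z^{d+1}$, are totally ordered. Moser \cite{Moser86} showed that entire minimizers without self-intersections are plane-like and exist for every slope, and Bangert \cite{Bangert} classified them. Much less is known when only the growth of $u$ is prescribed. Building on the work of Avellaneda and Lin \cite{AL}, Moser and Struwe \cite{MS} proved that linear growth forces $u$ to be plane-like if $F$ does not depend on $u$. They asked whether this holds for minimizers of general periodic integrands \cite[Question 1, p.~4]{MS}. Abedin and Feldman \cite{AF} record the question as open. They make progress on its analogue for a two-phase free boundary problem, where non-degenerate entire minimizers are shown to grow sublinearly away from a two-plane solution; see \cite{Feldman} for the one-phase case.

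In the free boundary problem the homogenized functional has a good regularity theory, which minimizers inherit at large scales. For \eqref{e.energy} there is no such theory to inherit. Dependence on $u$ pins the interface, and the homogenized integrand typically has corners \cite{Senn}. This happens already for the pendulum potential $V(u)=1-\cos2\pi u$.

The hypothesis of Moser and Struwe says that the medium is invariant under vertical translations. Our main result treats a continuous translation symmetry in any other direction (see Remark \ref{r.direction}). The dependence on $u$ and on the remaining $d-1$ variables is arbitrary, and minimality is not assumed.

\begin{theorem}[Liouville property under one symmetry]\label{t.main}
Suppose that $F$ does not depend on $x_d$, and let $u$ be an entire solution with bounded gradient. Then one of the following holds.
\begin{enumerate}[label=(\roman*)]
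\item $|u(x+te_d)-u(x)|\le1$ for all $x\in\R^d$ and $t\in\R$.
\item There is $q\in\R^d$ such that $\inf q_d\,\partial_du>0$ and
\[u(x+z)=u(x)+q\cdot z\quad\text{for all } z\in\Z^{d-1}\times\R\text{ with } q\cdot z\in\Z.\]
\end{enumerate}
\end{theorem}

In case (ii) the function $u-q\cdot x$ is periodic with respect to a lattice of full rank, so $u$ is plane-like. Every integer translate of $u$ has the form $u(\cdot+se_d)$, and the graphs of these functions foliate $\R^{d+1}$. Hence $u$ has no self-intersections and, by the usual calibration, is an entire minimizer.

For autonomous integrands the gradient bound follows from linear growth.

\begin{theorem}[Large scale Lipschitz estimate]\label{t.lipschitz}
Suppose that $F=F(u,p)$ satisfies \eqref{e.M}. If $u$ is a solution in $B_R$ with $R\ge1$, then
\[|\nabla u(0)|\le C\Big(1+\frac1R\osc_{B_R}u\Big),\]
where $C$ depends only on $d$ and $\Lambda$.
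\end{theorem}

Together these results settle the question of Moser and Struwe for autonomous integrands, with a stronger conclusion than was asked for.

\begin{theorem}[Bounded or one-dimensional]\label{t.autonomous}
Suppose that $F=F(u,p)$ satisfies \eqref{e.M}, and let $u$ be an entire solution with
\[\liminf_{R\to\infty}\frac1R\osc_{B_R}u<\infty.\]
Then either $\osc_{\R^d}u\le1$, or $u(x)=U(q\cdot x)$ for some $q\ne0$ and some $U$ with $U'>0$ and $U(t+1)=U(t)+1$. In both cases $u$ is plane-like.
\end{theorem}

For instance, in every dimension an unbounded entire solution of $\Delta u=\sin u$ with at most linear growth is one-dimensional. The constant $1$ is optimal, as the heteroclinic orbit of the pendulum shows. Solutions of the first kind need not be one-dimensional, even if they are minimizers: in dimensions $d\ge8$ this follows from the Allen--Cahn minimizers of Liu, Wang and Wei \cite{LWW}, after rescaling and extending the potential periodically.

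Our last result says that variables on which the medium does not depend are irrelevant to the question of Moser and Struwe.

\begin{theorem}[Reduction of the dimension]\label{t.reduction}
Suppose that $F$ satisfies \eqref{e.M} and depends on $x$ only through $\bar x=(x_1,\dots,x_k)$, where $1\le k<d$. Let $\bar F(\bar x,u,\bar p):=F(\bar x,u,(\bar p,0))$. If $u$ is an entire minimizer with bounded gradient, then either $u$ is plane-like, or
\[|u(x)-v(\bar x)|\le4\quad\text{for all }x\in\R^d\]
for some entire minimizer $v:\R^k\to\R$ of $\bar F$ with bounded gradient. In particular, if $F=F(x_1,u,p)$, then every entire minimizer with bounded gradient is plane-like.
\end{theorem}

We do not answer the question for integrands with no continuous symmetry. Note also that when $F$ depends on $x$ we assume a gradient bound, and not only linear growth.

The paper has two parts. Part 1 replaces the missing regularity theory of the homogenized problem by an estimate that is uniform in the scale. Its steps are the following.
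\begin{itemize}
\item Slide an integer translate of the graph of $u$ in the direction $e_d$ until it first meets the graph. Where the gap between the two is small, both are graphs in the direction $e_d$, see Lemma \ref{l.monotone}.
\item There the horizontal width of the gap solves a divergence form equation with no lower order terms. A truncation of it is a supersolution everywhere, which gives a weak Harnack inequality at all large scales, see Proposition \ref{p.weakharnack}.
\item Iterate this inequality to obtain Theorem \ref{t.lipschitz}.
\end{itemize}
Part 2 proves the Liouville theorems. Its steps are the following.
\begin{itemize}
\item Apply the weak Harnack inequality to $d$ extremal translates, and deduce that $u$ is asymptotic to a periodic monotone solution, see Proposition \ref{p.blowdown}.
\item Prove an improvement of flatness for the graph of $u$, viewed as a multivalued graph in the direction $e_d$, see Proposition \ref{p.improve}.
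\item Iterate down from infinity, see Section \ref{s.liouville}.
\end{itemize}
A multivalued graph can be flat and still have several sheets, so flatness alone does not give a Harnack inequality. The extremal translate is used a second time here. It shows that a flat graph has only one sheet over most of a ball (Lemma \ref{l.onesheet}).

The closest earlier results on autonomous integrands start from stronger hypotheses. Junginger-Gestrich and Valdinoci \cite{JV} study minimizers without self-intersections. Farina and Valdinoci \cite{FV} answer Bangert's question on self-intersections for autonomous semilinear problems, in low dimensions or for nonzero slope, assuming that the minimizer is already plane-like. Bounded solutions of semilinear equations are the subject of the conjectures of De Giorgi and Gibbons, see for example \cite{BHM}. For recent work on minimal foliations of tori see \cite{Nguyen}.

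Several ideas in the proofs come from elsewhere. We use the sliding method \cite{BN} and the partial hodograph transform \cite{KN}. Applying the weak Harnack inequality near an extreme value of the gradient is a familiar device for degenerate functionals \cite{DSS,CF,Mooney}; we need a version that holds before homogenization. The estimates for differences along the period lattice follow Moser and Struwe \cite{MS}. The improvement of flatness follows the scheme of Savin \cite{Savin} and De Silva \cite{DeSilva}, and it is iterated at large scales as in \cite{AL,AF}.

\subsection{Notation and conventions}
We write $x=(x',x_d)$. Balls are denoted $B_r(x)$, or $B_r$ when the center is the origin or plays no role, and $(f)_B$ is the average of $f$ over $B$. Constants $C$ and $c$ may change from line to line. Their dependence is stated in each section, and they never depend on the radius or center of a ball. The De Giorgi--Nash--Moser estimates for linear divergence form equations \cite[Chapter 8]{GT} are used freely.

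\begin{remark}\label{r.direction}
Suppose that $F$ is invariant under translations along some non-vertical line in $\R^{d+1}$. The closure of this line in $\R^{d+1}/\Z^{d+1}$ is a subtorus, so $F$ is also invariant along a non-vertical rational line. A change of variables in $GL(d,\Z)$ makes its direction $(e_d,\lambda)$. The substitution $u\mapsto u-\lambda x_d$ then produces a periodic integrand that does not depend on $x_d$.
\end{remark}

\part{A weak Harnack inequality and the Lipschitz estimate}

\section{Setting and preliminary results}

\subsection{Estimates at unit scale}
For $M\ge1$ let $\Lambda_M\ge1$ be such that $F_{pp}\ge\Lambda_M^{-1}\mathrm{Id}$ and $|D^2F|\le\Lambda_M$ on $\{|p|\le M\}$. By periodicity $|F_u|\le\Lambda_M$ there as well. We recall four standard facts; see \cite[Chapter 4]{LU}, \cite{GG} and \cite[Section 3]{Moser86}.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} A solution in $B_2$ with $|\nabla u|\le M$ satisfies $[\nabla u]_{C^\alpha(B_1)}\le C$, where $\alpha\in(0,1)$ and $C$ depend on $d,M,\Lambda_M$. The higher derivatives are bounded in $B_1$ in terms of $F$ and $M$.
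\item\label{E2} The difference of two solutions with gradients bounded by $M$ solves a linear uniformly elliptic divergence form equation, with all coefficients bounded in terms of $\Lambda_M$. If the difference is non-negative, it therefore satisfies the Harnack inequality on balls of bounded radius. In particular, two ordered solutions that touch in a connected open set coincide.
\item\label{E3} Let $w\in C^2(B_1)$, $|w|\le K$, solve $\nabla\cdot a(x,w,\nabla w)=a_0(x,w,\nabla w)$, where $a_p$ is symmetric, $\lambda^{-1}\mathrm{Id}\le a_p\le\lambda\,\mathrm{Id}$, and
\[(|a|+|a_u|)(1+|p|)+|a_x|+|a_0|\le\lambda(1+|p|^2).\]
Then $|\nabla w(0)|\le C(d,\lambda,K)$. Under \eqref{e.M} this applies to \eqref{e.EL}, after subtracting a constant from $F_p$ and an integer from $u$. It bounds $|\nabla u(0)|$ in terms of $d$, $\Lambda$ and $\osc_{B_1}u$.
\item\label{E4} Under \eqref{e.M}, minimizers are smooth solutions. In a smooth bounded domain, minimizers with Lipschitz boundary data exist and are continuous up to the boundary.
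\end{enumerate}

\subsection{The partial hodograph transform}\label{s.hodograph}
Suppose that $F$ does not depend on $x_d$. For a solution $u$ set
\[\Phi(x):=(x',u(x)).\]
Near a point where $\partial_du>0$ the map $\Phi$ is a diffeomorphism, and the \emph{hodograph} $h$ of $u$ is defined by $h(\Phi(x))=x_d$. With $y=\Phi(x)$ we have $\nabla u=\pi(\nabla h)$, where $\pi(\xi):=(-\xi',1)/\xi_d$, and $dx=\partial_dh\,dy$. The energy thus becomes $\int G(y,\nabla h)\,dy$ with
\[G(y,\xi):=\xi_d\,F(y',y_d,\pi(\xi)),\]
where $y_d$ occupies the slot of $u$. Consequently
\begin{equation}\label{e.hodograph}
\nabla\cdot G_\xi(y,\nabla h)=0.
\end{equation}
The integrand $G$ is $\Z^d$-periodic in $y$ and does not depend on $h$. Moreover
\[G_{\xi\xi}=\xi_d\,(D\pi)^TF_{pp}\,D\pi>0.\]
The map $\pi$ is a projective involution of the half-space $\{\xi_d>0\}$, so it maps segments to segments. Hence, if two solutions have gradients in the convex set $\{|p|\le M,\ p_d\ge c_0\}$, then the difference $\psi$ of their hodographs satisfies
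\begin{equation}\label{e.hododiff}
\nabla\cdot(A\nabla\psi)=0,
\end{equation}
with a symmetric matrix $A$ whose ellipticity depends only on $M$, $\Lambda_M$ and $c_0$. Here $A$ is the average of $G_{\xi\xi}$ over the segment between the two hodograph gradients.

\section{A large scale weak Harnack inequality}\label{s.weakharnack}

In this section $F$ does not depend on $x_d$. Fix $k\in\Z^{d-1}\times\{0\}$, an integer $m\ge1$ and $T>0$. For a solution $u$ define the \emph{gaps}
\[g_s(x):=u(x)+m-u(x+k+se_d),\qquad 0\le s\le T.\]
Each gap is a difference of two solutions. We put $z:=k+Te_d$ and fix $N\ge|k|+m+T+T^{-1}$. Constants in this section depend only on $d$, $M$, $\Lambda_M$ and $N$.

\begin{proposition}[Weak Harnack inequality for the gap]\label{p.weakharnack}
There are $R_0$ and $C$ with the following property. Let $R\ge R_0$ and let $u$ be a solution in $B_{4R}$ with $|\nabla u|\le M$. Suppose that
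\begin{equation}\label{e.ordered}
g_0\ge1\quad\text{and}\quad g_s\ge0\ \text{ for all } s\in[0,T]\qquad\text{in }B_{3R}.
\end{equation}
Then
\[(g_T)_{B_R}\le C\inf_{B_R}g_T.\]
\end{proposition}

The equation in \ref{E2} has a zeroth order term, so by itself it gives only a constant that grows exponentially in $R$. The uniform bound comes from the following lemma.

\begin{lemma}[A small gap forces monotonicity]\label{l.monotone}
There are $0<\delta<c_0<1$ such that, under the hypotheses of Proposition \ref{p.weakharnack}, if $x\in B_{2R}$ and $g_T(x)<\delta$, then
\[\partial_du\ge c_0\quad\text{in }B_1(x)\cup B_1(x+z).\]
\end{lemma}

\begin{proof}
Let $B:=B_{N+2}(x)$. We take $R_0$ so large that the concentric double of $B$ lies in $B_{3R}$ and $|z|<R$. By \ref{E2} there is $C_1$ with $\sup_Bg_s\le C_1\inf_Bg_s$ for all $s\in[0,T]$. In particular $0\le g_T\le C_1\delta$ in $B$.

Let $J$ be a large integer and $\ell:=T/J<1$. The following sum telescopes:
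\[\sum_{j=0}^{J-1}(g_{T-\ell}-g_T)(x-j\ell e_d)=u(x+z)-u(x+k)=g_0(x)-g_T(x)\ge\tfrac12,\]
provided $\delta\le\frac12$. So $g_{T-\ell}\ge1/(2J)$ at some point of $B$, and therefore $g_{T-\ell}\ge\ell/(2C_1T)$ in all of $B$. For $y\in B_1(x)$ we get
\[u(y+z)-u(y+z-\ell e_d)=g_{T-\ell}(y)-g_T(y)\ge\frac{\ell}{2C_1T}-C_1\delta.\]
The difference $u(y)-u(y-\ell e_d)$ equals the left side plus $g_T(y)-g_T(y-\ell e_d)$, so it is at least $\ell/(2C_1T)-2C_1\delta$. By \ref{E1},
\[\min\{\partial_du(y),\partial_du(y+z)\}\ge\frac1{2C_1T}-\frac{2C_1\delta}{\ell}-C\ell^\alpha.\]
Choose first $\ell$ and then $\delta$ small.
\end{proof}

\subsection{Proof of Proposition \ref{p.weakharnack}}
Let $O:=\{x\in B_{2R}:g_T(x)<\delta\}$. For $x\in O$, the function $s\mapsto u(x+z+se_d)$ has derivative in $[c_0,M]$ on $(-1,1)$, and it equals $u(x)+m-g_T(x)$ at $s=0$. Hence there is a unique $\tau(x)\in(-1,1)$ with
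\[u(x+z+\tau(x)e_d)=u(x)+m.\]
The function $\tau$ is smooth in $O$, and
\begin{equation}\label{e.tau}
M^{-1}g_T\le\tau\le c_0^{-1}g_T\quad\text{in }O.
\end{equation}

Fix $x_0\in O$. Let $h^0$ be the hodograph of $u$ near $x_0$, and let $h^1$ be the hodograph of the solution $u(\cdot+z)-m$ near $x_0+\tau(x_0)e_d$. Both are defined near $\Phi(x_0)$, and $\tau=(h^1-h^0)\circ\Phi$ near $x_0$. By Lemma \ref{l.monotone}, the difference $h^1-h^0$ solves \eqref{e.hododiff}. Changing variables back to $x$ gives
\[\nabla\cdot(\tilde A\nabla\tau)=0,\qquad \tilde A:=\partial_du\,(D\Phi)^{-1}(A\circ\Phi)(D\Phi)^{-T}.\]
The matrix $\tilde A(x)$ is determined by $x$, $u(x)$, $\nabla u(x)$ and $\nabla u(x+z+\tau(x)e_d)$. It is therefore well defined in all of $O$, and it is uniformly elliptic there. Extend it by the identity to $B_{2R}\setminus O$.

Let $\delta':=\delta/(2M)$, and define $\bar\tau:=\min\{\tau,\delta'\}$ in $O$ and $\bar\tau:=\delta'$ in $B_{2R}\setminus O$. By \eqref{e.tau}, $\bar\tau=\delta'$ on the open set $\{g_T>\delta/2\}$. This set and $O$ cover $B_{2R}$, so $\bar\tau$ is a non-negative weak supersolution of $\nabla\cdot(\tilde A\nabla\,\cdot\,)$ in all of $B_{2R}$. The weak Harnack inequality for this operator is scale invariant, and gives $(\bar\tau)_{B_R}\le C\inf_{B_R}\bar\tau$. Finally $g_T\le m+M|z|$, which together with \eqref{e.tau} shows that $c\,g_T\le\bar\tau\le Cg_T$ in $B_{2R}$. \qed

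\section{Lipschitz regularity for autonomous integrands}

In this section $F=F(u,p)$ satisfies \eqref{e.M}, and constants depend only on $d$ and $\Lambda$. The class of such integrands is invariant under rotations of $p$. It is also invariant under the following scaling. If $L\ge1$ and $u$ is a solution, then $u(\cdot/L)$ is a solution for
\[F^L(u,p):=L^{-2}F(u,Lp),\]
and $F^L$ satisfies \eqref{e.M} with the same $\Lambda$. By \ref{E3} there is $C_0\ge1$ such that $|\nabla u(0)|\le C_0$ for every solution with $\osc_{B_1}u\le1$. Fix $D:=2C_0+1$.

We say that $v$ satisfies $H(T,r)$ if
\[v(x+z)\le v(x)+1\quad\text{for all }x\in B_r\text{ and }|z|\le T.\]
This means that the level sets $\{v=t\}$ and $\{v=t+1\}$ are at least $T$ apart. The next lemma says that the separation improves when the average slope is small.

\begin{lemma}\label{l.separation}
There are $\kappa>0$ and $K_1\ge D$ with the following property. Let $v$ be a solution in $B_{2r}$ with $|\nabla v|\le2$ and $r\ge K_1(1+\osc_{B_{2r}}v)$. If $\frac12\le T\le D$, then $H(T,r)$ implies $H(T+\kappa,r/3)$.
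\end{lemma}

\begin{proof}
Let $e$ be a unit vector. After a rotation we may assume that $e=e_d$. Take $k=0$, $m=1$ and $R=r/3$ in Section \ref{s.weakharnack}. Then $g_0=1$, so $H(T,r)$ gives \eqref{e.ordered}. The symmetric difference of $B_R$ and $B_R+Te$ has measure at most $CTR^{d-1}$. Hence, for $K_1$ large,
\[(g_T)_{B_R}\ge1-\frac{CT}{R}\osc_{B_{2r}}v\ge\frac12.\]
Proposition \ref{p.weakharnack} gives $g_T\ge c$ in $B_R$. Since $|\nabla v|\le2$, it follows that $v(x+se)\le v(x)+1$ for $x\in B_R$ and $0\le s\le T+c/2$.
\end{proof}

\subsection{Proof of Theorem \ref{t.lipschitz}}
Shrinking the ball slightly, we may assume that $u$ is smooth up to $\partial B_R$. Let $x_0$ maximize $(R-|x|)|\nabla u(x)|$, and set $L:=|\nabla u(x_0)|$ and $\rho:=(R-|x_0|)/2$. Then
\[R|\nabla u(0)|\le2\rho L,\qquad |\nabla u|\le2L\ \text{ in }B_\rho(x_0).\]
The theorem follows if $L\le D$, or if $\rho L\le K(1+\osc_{B_R}u)$ with $K$ a constant. Suppose that both inequalities fail for a large $K$.

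The function $v(x):=u(x_0+x/L)$ is a solution for $F^L$ in $B_{\rho L}$. It has $|\nabla v|\le2$ and $|\nabla v(0)|=1$, so it satisfies $H(\frac12,\rho L/2)$. If $K$ is large enough, we can apply Lemma \ref{l.separation} repeatedly, at most $\lceil D/\kappa\rceil$ times, and reach $H(D,r)$ for some $r\ge D$. In particular $\osc_{B_{D/2}}v\le1$. The function $v(Dx/2)$ is a solution for $F^{2L/D}$, where $2L/D\ge1$, and its oscillation in $B_1$ is at most one. Hence $D/2\le C_0$, which contradicts the choice of $D$. \qed

\part{Improvement of flatness and the Liouville property}

In Sections \ref{s.blowdown} and \ref{s.flat}, $F$ does not depend on $x_d$ and $u$ is an entire solution with $|\nabla u|\le M$ for which alternative (i) of Theorem \ref{t.main} fails. After replacing $x_d$ by $-x_d$ if necessary, we have
\begin{equation}\label{e.crossing}
u(x+te_d)>u(x)+1\quad\text{for some }x\in\R^d\text{ and }t>0.
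\end{equation}

\section{The blow-down}\label{s.blowdown}

\begin{proposition}\label{p.blowdown}
There are $q\in\R^d$ with $q_d>0$, a number $\delta>0$ and an entire solution $v$ such that the following hold, with $T:=1/q_d$.
\begin{enumerate}[label=(\alph*)]
\item The gap $g:=u+1-u(\cdot+Te_d)$ is non-negative, and $\partial_du>0$ on $\{g<\delta\}$.
\item $u(x)=q\cdot x+o(|x|)$ as $|x|\to\infty$.
\item $v$ satisfies alternative (ii) of Theorem \ref{t.main} with this $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(k_d,m_d):=(0,1)$. For $j<d$ let $(k_j,m_j):=(e_j,m)$, where $m\ge M+1$ is an integer. Denote the corresponding gaps by $g^j_s$. Then $g^j_0\ge1$. Define
\[T_j:=\sup\{t\ge0:\ g^j_s\ge0\text{ in }\R^d\text{ for all }s\in[0,t]\}\ge1/M.\]
If $T_j$ is finite, put $g^j:=g^j_{T_j}\geq0$ and $z_j:=k_j+T_je_d$. Then $\inf g^j=0$, since otherwise the gradient bound would allow a larger value of $t$. Proposition \ref{p.weakharnack} gives
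\begin{equation}\label{e.mean}
(g^j)_{B_R}\le C\inf_{B_R}g^j\to0\quad\text{as }R\to\infty.
\end{equation}

By \eqref{e.crossing}, $T_d$ is finite. Choose points $x_i$ with $g^d(x_i)\to0$. By \ref{E2}, $g^d(x_i+\cdot)\to0$ locally uniformly, so $u(x_i+nT_de_d)-u(x_i)\to n$ for each positive integer $n$. Thus $u(x+se_d)-u(x)$ is unbounded above over $x\in\R^d$ and $s\ge0$. It follows that every $T_j$ is finite.

The vectors $z_1,\dots,z_d$ form a basis of $\R^d$. Define $q$ by $q\cdot z_j=m_j$. Then $q_d=1/T_d$, and (a) follows from Lemma \ref{l.monotone}.

The function $f:=u-q\cdot x$ satisfies $f(x+z_j)-f(x)=-g^j(x)$. The rescalings $R^{-1}f(R\,\cdot)$ are uniformly Lipschitz. By \eqref{e.mean}, any locally uniform limit $f_\infty$ of them as $R\to\infty$ satisfies $z_j\cdot\nabla f_\infty=0$ in the sense of distributions, for every $j$. Since $f_\infty(0)=0$, it vanishes identically. This proves (b).

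By \eqref{e.mean} there are points at which $\sum_jg^j$ is arbitrarily small. By \ref{E2} there are then $n_i\in\Z^d$ such that $g^j(n_i+\cdot)\to0$ locally uniformly for all $j$. By \ref{E1}, a subsequence of $u(n_i+\cdot)-\lfloor u(n_i)\rfloor$ converges in $C^2_{loc}$ to an entire solution $v$. It satisfies $v(\cdot+z_j)=v+m_j$, and $\partial_dv\ge c_0$ by Lemma \ref{l.monotone}. The $z_j$ generate the group $\{z\in\Z^{d-1}\times\R:q\cdot z\in\Z\}$, so (c) holds.
\end{proof}

\section{Improvement of flatness}\label{s.flat}

We keep the notation of Proposition \ref{p.blowdown}. Constants in this section may depend on $F$, $M$, $q$, $\delta$ and $v$.

The hodograph $h_0$ of $v$ is a smooth solution of \eqref{e.hodograph} in $\R^d$. It is the sum of a linear function and a $\Z^d$-periodic function, and $h_0(y+e_d)=h_0(y)+T$. We measure the horizontal distance from the graph of $u$ to the graph of $v$ by
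\[\phi(x):=x_d-h_0(\Phi(x)),\qquad \Phi(x)=(x',u(x)).\]
Our aim is to show that $\phi$ is constant. By Proposition \ref{p.blowdown}(b), the map $\Phi:\R^d\to\R^d$ is proper and onto, and
\begin{equation}\label{e.sublinear}
\phi(x)=o(|\Phi(x)|)\quad\text{as }|x|\to\infty.
\end{equation}
We do not yet know that $\Phi$ is injective, so $\phi$ is a multivalued function of $y=\Phi(x)$. For a ball $B$ in the $y$ variables and a continuous function $w$ on $\overline B$, define
\[\flt(w,B):=\osc_{\Phi^{-1}(\overline B)}(\phi-w\circ\Phi).\]
We write $\ell_\xi(y):=\xi\cdot y$. The main result of this section is the following.

\begin{proposition}[One-step improvement of flatness]\label{p.improve}
There are $\theta,\ep_2\in(0,1)$ and $K,C\ge1$ with the following property. If $|\xi|\le\ep_2$, $K/r\le\ep\le\ep_2$ and $\flt(\ell_\xi,B_r)\le\ep r$, then there is $\xi'$ with
\[|\xi'-\xi|\le C\ep\qquad\text{and}\qquad\flt(\ell_{\xi'},B_{\theta r})\le\tfrac12\ep\,\theta r.\]
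\end{proposition}

\subsection{Barriers}
Our barriers solve a uniformly elliptic modification of \eqref{e.hodograph}. Let $A(y):=G_{\xi\xi}(y,\nabla h_0)$, and for small $\eta\in\R^d$ write
\[G(y,\nabla h_0+\eta)=G(y,\nabla h_0)+G_\xi(y,\nabla h_0)\cdot\eta+\tfrac12A(y)\eta\cdot\eta+E(y,\eta).\]
Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$. For a small fixed $\eta_0>0$, with $2\eta_0<\inf\partial_dh_0$, define
\[b(y,\eta):=\nabla_\eta\Big[\tfrac12A(y)\eta\cdot\eta+\chi(\eta/\eta_0)E(y,\eta)\Big].\]
The remainder $E$ is cubic, so the Hessian in $\eta$ of the second term is $O(\eta_0)$. Thus $b$ is smooth and periodic in $y$, the matrix $b_\eta$ is symmetric and uniformly elliptic, $b(y,0)=0$, and $|b_y|\le C|\eta|$. Put
\[\mathcal Aw:=-\nabla\cdot b(y,\nabla w).\]
Where $|\nabla w|<\eta_0$, the equation $\mathcal Aw=0$ says exactly that $h_0+w$ solves \eqref{e.hodograph}.

Dirichlet problems for $\mathcal A$ are solved by minimizing a uniformly convex functional, and solutions with smooth right side are smooth in the interior. For any $w_1,w_2$ we have $\mathcal Aw_1-\mathcal Aw_2=-\nabla\cdot(\hat A\nabla(w_1-w_2))$ with $\hat A$ symmetric and uniformly elliptic. Note that $\mathcal A0=0$. Minimizing over periodic functions gives, for each $\xi\in\R^d$, a solution $w_\xi$ of $\mathcal Aw_\xi=0$ such that $w_\xi-\ell_\xi$ is $\Z^d$-periodic and $w_\xi(0)=0$. For $\xi=0$ it is the zero function.

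\begin{lemma}[Estimates for barriers]\label{l.barriers}
There are $r_0$, $C$ and $\alpha\in(0,1)$ such that the following hold for $r\ge r_0$.
\begin{enumerate}[label=(\roman*)]
\item If $\mathcal Aw=f$ in $B_r(y_0)$ with $f$ smooth, then
\[|\nabla w(y_0)|\le C\Big(\frac1r\osc_{B_r(y_0)}w+r\|f\|_{L^\infty}\Big).\]
\item $|\nabla w_\xi|+|w_\xi-\ell_\xi|\le C|\xi|$ in $\R^d$.
\item If $\mathcal Aw=0$ in $B_r$ and $\osc_{B_r}(w-w_\xi)\le\ep r$ with $|\xi|,\ep\le1$, then there is $\xi'$ with $|\xi'-\xi|\le C\ep$ and
\[\osc_{B_{\theta r}}(w-\ell_{\xi'})\le C\ep\,\theta^{1+\alpha}r+C\quad\text{for all }0<\theta\le\tfrac18.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta_jw:=w(\cdot+e_j)-w$. The balls below are concentric with $B_r$, and $Q$ is a unit cube with the same center.

(i) Let $S$ be the quantity in parentheses. By the Caccioppoli inequality $(|\nabla w|^2)_{B_{3r/4}}\le CS^2$, and so $(|\delta_jw|^2)_{B_{r/2}}\le CS^2$. By periodicity, $\delta_jw$ solves a linear equation with right side
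\[\delta_jf=\partial_j\int_0^1f(\cdot+te_j)\,dt.\]
The local boundedness estimate gives $|\delta_jw|\le CS$ in $B_{r/4}$. Any point of $B_\rho$ is joined to $Q$ by a lattice path of at most $C\rho$ steps. Hence, for $2\sqrt d\le\rho\le r/8$,
\[\osc_{B_\rho}w\le\osc_Qw+C\rho S.\]
On the other hand, the H\"older estimate for the linear equation satisfied by $w$ gives
\[\osc_Qw\le C\rho^{-\alpha}\Big(\osc_{B_\rho}w+\rho^2\|f\|_{L^\infty}\Big).\]
Fix $\rho$ so that $C\rho^{-\alpha}\le\frac12$, and take $r_0\ge8\rho$. Then $\osc_{B_1}w\le CS$. The field $b(y,S\eta)/S$ satisfies the same bounds as $b$, so \ref{E3} applies to $(w-w(y_0))/S$ and proves (i).

(ii) Apply (i) to $w_\xi$ and let $r\to\infty$ to get $|\nabla w_\xi|\le C|\xi|$. The second bound follows by periodicity.

(iii) The Caccioppoli inequality for $w-w_\xi$ gives $(|\nabla(w-w_\xi)|^2)_{B_{3r/4}}\le C\ep^2$. The function $\delta_jw-\xi_j=\delta_j(w-w_\xi)$ solves a homogeneous linear equation. Let $\xi'_j$ be the value of $\delta_jw$ at the center. Then $|\xi'_j-\xi_j|\le C\ep$, and
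\[|\delta_jw-\xi_j'|\le C\ep(\rho/r)^\alpha\quad\text{in }B_\rho,\qquad\rho\le r/4.\]
By (i) and (ii), after increasing $r_0$, we have $\osc_Q(w-\ell_{\xi'})\le C$. Summing along lattice paths from $B_{\theta r}$ to $Q$ gives the claim.
\end{proof}

The next lemma compares $\phi$ with barriers. It needs no monotonicity of $u$, because monotonicity is automatic at contact points.

\begin{lemma}[Comparison]\label{l.comparison}
Let $P\subset\R^d$ be compact and $O\subset P$ open. Suppose that $w\in C(P)$ satisfies $\mathcal Aw=0$ and $|\nabla w|<\eta_0$ in $O$. Then the minimum and the maximum of $\phi-w\circ\Phi$ over $\Phi^{-1}(P)$ are both attained in $\Phi^{-1}(P\setminus O)$.
\end{lemma}

\begin{proof}
The set $Z$ of minimum points is compact and non-empty. Suppose that $Z\subset\Phi^{-1}(O)$, and let $x_0\in Z$. With $h:=h_0+w$, the function $x_d-h(\Phi(x))$ has a local minimum at $x_0$. Differentiating in $x_d$ gives $\partial_dh(\Phi(x_0))\,\partial_du(x_0)=1$, so $\partial_du(x_0)>0$. Let $h_u$ be the hodograph of $u$ near $x_0$. Both $h_u$ and $h$ solve \eqref{e.hodograph}, and $h_u-h$ has a local minimum at $\Phi(x_0)$. By the strong maximum principle $h_u-h$ is constant near that point. So $Z$ is open, which is impossible. The argument for the maximum is the same.
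\end{proof}

\subsection{Harnack inequality for flat solutions}

\begin{lemma}[One sheet over most of a ball]\label{l.onesheet}
For every ball $B$ of radius $r$,
\[\big|\{y\in B:\ \#\Phi^{-1}(y)>1\}\big|\le C\big(\flt(0,B)+1\big)r^{d-1}.\]
\end{lemma}

\begin{proof}
Fix $x'$ such that $\{t:(x',t)\in\overline B\}$ is an interval $[t_1,t_2]$. We drop $x'$ from the notation, so that $u$, $g$, $\phi$ and $h_0$ are functions of one variable. Let $a_1$ and $a_2$ be the first and last points at which $u\in[t_1,t_2]$, and let $I:=[a_1,a_2]$. Since $u\to\pm\infty$ at $\pm\infty$, we have $u(a_i)=t_i$. Therefore
\[|I|=h_0(t_2)-h_0(t_1)+\phi(a_2)-\phi(a_1)\le T(t_2-t_1)+C+\flt(0,B).\]
We also have
\[\int_I\big(u(s+T)-u(s)\big)\,ds=\int_{a_2}^{a_2+T}u-\int_{a_1}^{a_1+T}u\ge T(t_2-t_1)-MT^2.\]
Subtracting gives $\int_Ig\le\flt(0,B)+C$. By Proposition \ref{p.blowdown}(a) and Chebyshev's inequality, the set $I':=\{s\in I:u'(s)\le0\}$ has measure at most $\delta^{-1}(\flt(0,B)+C)$. A value in $[t_1,t_2]$ that $u$ takes more than once is taken at some point of $I'$. The set of such values therefore has measure at most $M|I'|$. Integrate over $x'$.
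\end{proof}

\begin{lemma}[Decay of the oscillation]\label{l.harnack}
There are $\ep_1,c_1\in(0,1)$ and $r_1$ such that, for balls with any center, if $r\ge r_1$, $|\xi|\le\ep_1$ and $\flt(w_\xi,B_r)\le\ep_1r$, then
\[\flt(w_\xi,B_{r/2})\le(1-c_1)\flt(w_\xi,B_r).\]
\end{lemma}

\begin{proof}
Let $\omega:=\flt(w_\xi,B_r)$, which we may assume positive. Adding a constant to $w_\xi$, we arrange that $\sigma:=\phi-w_\xi\circ\Phi$ satisfies $0\le\sigma\le\omega$ on $\Phi^{-1}(\overline B_r)$. Define
\begin{align*}
E^+&:=\{y\in B_{r/2}:\ \sigma>\omega/3\text{ on }\Phi^{-1}(y)\},\\
E^-&:=\{y\in B_{r/2}:\ \sigma<2\omega/3\text{ on }\Phi^{-1}(y)\}.
\end{align*}
These sets are open because $\Phi$ is proper. Every $y\in B_{r/2}$ with a single preimage belongs to one of them. By Lemma \ref{l.barriers}(ii), $\flt(0,B_r)\le C\ep_1r$. So for $\ep_1$ small and $r_1$ large, Lemma \ref{l.onesheet} shows that one of $E^\pm$ has measure at least $\frac14|B_{r/2}|$. We treat the case of $E^+$; the other case is symmetric.

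Choose $f\in C_c^\infty(E^+)$ with $0\le f\le1$ and $\int f\ge\frac18|B_{r/2}|$. For a small constant $c_2>0$, solve
\[\mathcal Aw=c_2\,\omega r^{-2}f\ \text{ in }B_r,\qquad w=w_\xi\ \text{ on }\partial B_r.\]
The function $\psi:=w-w_\xi$ solves a linear uniformly elliptic equation with the same right side and zero boundary values. By the global bound we can fix $c_2$ so that $0\le\psi\le\omega/3$. The energy identity gives $\int f\psi\ge c\,\omega r^d$. So by the weak Harnack inequality, $\psi\ge2c_1\omega$ in $\overline B_{r/2}$ for some $c_1>0$. By the boundary H\"older estimate there is $\kappa\in(0,\frac14)$ such that $\psi\le c_1\omega$ on $\partial P$, where $P:=\overline B_{(1-\kappa)r}$. The constants $c_1,c_2,\kappa$ do not depend on $\ep_1$ or $r_1$.

Take $r_1\ge r_0/\kappa$ and apply Lemma \ref{l.barriers}(i) in the balls $B_{\kappa r}(y)$, $y\in P$. This gives $|\nabla w|\le C\ep_1/\kappa<\eta_0$ in $P$, if $\ep_1$ is small. We now use Lemma \ref{l.comparison} with $O$ equal to the interior of $P$ minus the support of $f$. The function $\phi-w\circ\Phi=\sigma-\psi\circ\Phi$ is positive over the support of $f$, and it is at least $-c_1\omega$ over $\partial P$. Hence it is at least $-c_1\omega$ over all of $P$. It follows that $\sigma\ge c_1\omega$ on $\Phi^{-1}(\overline B_{r/2})$.
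\end{proof}

\subsection{Proof of Proposition \ref{p.improve}}
We will choose $\theta$, then a small number $\kappa>0$, and then $\ep_2$ and $K$. The constants $C$ below do not depend on these choices. Note that $r\ge K$ and $\ep r\ge K$. By Lemma \ref{l.barriers}(ii), $\flt(w_\xi,B_r)\le2\ep r$ for $K$ large. Let $\sigma:=\phi-w_\xi\circ\Phi$.

\emph{Step 1.} We approximate $\sigma$ by a single-valued H\"older function. Suppose that $2\ep_2\le\kappa\ep_1$ and $\kappa K\ge r_1$. Then Lemma \ref{l.harnack} applies in every ball contained in $B_r$ whose radius is at least $\kappa r$. Iterating it, we find $\beta\in(0,1)$, depending only on $c_1$, such that
\[|\sigma(x)-\sigma(\tilde x)|\le C\ep r\bigg[\Big(\frac{|\Phi(x)-\Phi(\tilde x)|}{r}\Big)^\beta+\kappa^\beta\bigg]\qquad\text{for }x,\tilde x\in\Phi^{-1}(\overline B_{r/2}).\]
With the same constant $C$, let $\tilde\sigma$ be the mollification at scale $\kappa r$ of
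\[y\mapsto\min_{x\in\Phi^{-1}(\overline B_{r/2})}\Big\{\sigma(x)+C\ep r\,\big(|y-\Phi(x)|/r\big)^\beta\Big\}.\]
Then $\tilde\sigma$ is smooth, $[\tilde\sigma]_{C^\beta}\le C\ep r^{1-\beta}$, and $|\sigma-\tilde\sigma\circ\Phi|\le C\ep r\kappa^\beta$ on $\Phi^{-1}(\overline B_{r/2})$.

\emph{Step 2.} We compare $\phi$ with an exact solution. Solve
\[\mathcal Aw=0\ \text{ in }B_{r/2},\qquad w=w_\xi+\tilde\sigma\ \text{ on }\partial B_{r/2}.\]
The global H\"older estimate for the linear equation satisfied by $w-w_\xi$ gives
\[[w-w_\xi]_{C^\gamma(B_{r/2})}\le C\ep r^{1-\gamma}\]
for some $\gamma\in(0,\beta]$ independent of $\kappa$. Let $P:=\overline B_{(1/2-\kappa)r}$. Then $|w-w_\xi-\tilde\sigma|\le C\ep r\kappa^\gamma$ on $\partial P$. By Lemma \ref{l.barriers}(i) and (ii), $|\nabla w|\le C\ep_2/\kappa<\eta_0$ in $P$, provided $\ep_2$ is small and $\kappa K\ge r_0$. Lemma \ref{l.comparison} and Step 1 now give
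\[|\phi-w\circ\Phi|\le C\ep r\kappa^\gamma\quad\text{on }\Phi^{-1}(P).\]

\emph{Step 3.} Since $\osc_{B_{r/2}}(w-w_\xi)\le C\ep r$, Lemma \ref{l.barriers}(iii) applies in $B_{r/2}$. It provides $\xi'$ with $|\xi'-\xi|\le C\ep$ such that, for $\theta\le\frac1{16}$,
\[\flt(\ell_{\xi'},B_{\theta r})\le C\ep r\big(\theta^{1+\alpha}+\kappa^\gamma\big)+C\le C\ep r\big(\theta^{1+\alpha}+\kappa^\gamma+K^{-1}\big).\]
Choose $\theta$ so that $C\theta^\alpha\le\frac16$, and then $\kappa\le\frac18$ so that $C\kappa^\gamma\le\theta/6$. Finally choose $\ep_2$ and $K$ to meet the requirements above and $CK^{-1}\le\theta/6$. \qed

\section{Liouville property of entire solutions}\label{s.liouville}

\subsection{Proof of Theorem \ref{t.main}}
Suppose that (i) fails, and adopt the setting of Sections \ref{s.blowdown} and \ref{s.flat}. Let $\ep>0$ be small. By \eqref{e.sublinear} there is $R\ge K/\ep$ with $\flt(0,B_R)\le\ep R$. Let $J\ge1$ be the first integer with $(2^{-J}\ep)(\theta^JR)<K$. Starting from $\xi_0=0$, we apply Proposition \ref{p.improve} $J$ times and obtain vectors $\xi_j$ with
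\[|\xi_j|\le2C\ep,\qquad\flt(\ell_{\xi_j},B_{\theta^jR})\le(2^{-j}\ep)(\theta^jR),\qquad 0\le j\le J.\]
The first bound ensures that $|\xi_j|\le\ep_2$ at each step. The minimality of $J$ gives $\theta^JR\ge\theta K/\ep$. Hence
\[\flt(0,B_\rho)\le K+4C\ep\rho\qquad\text{for all }\rho\le\theta K/\ep.\]
Letting $\ep\to0$ and then $\rho\to\infty$ shows that $\osc_{\R^d}\phi\le K$.

Lemma \ref{l.harnack} with $\xi=0$ now applies in all large balls, and gives $\osc_{\R^d}\phi\le(1-c_1)\osc_{\R^d}\phi$. So $\phi$ equals a constant $s$. This means that $x_d-s=h_0(x',u(x))$, that is, $u=v(\cdot-se_d)$. By Proposition \ref{p.blowdown}(c), $u$ satisfies (ii). \qed

\subsection{Proof of Theorem \ref{t.autonomous}}
For any $x$ we have $B_{R/2}(x)\subset B_R$ when $R$ is large, so Theorem \ref{t.lipschitz} shows that $\nabla u$ is bounded. Suppose that $\osc_{\R^d}u>1$. Choose two points at which the values of $u$ differ by more than one, and rotate so that the line through them is parallel to $e_d$. Then alternative (ii) of Theorem \ref{t.main} holds. We may assume that $\partial_du>0$.

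For each $j$ the quotient $\partial_ju/\partial_du$ is periodic, so it attains its maximum $\lambda_j$. The function $\lambda_j\partial_du-\partial_ju$ is non-negative and vanishes at a point. Since $F$ is autonomous, it solves the linearization of \eqref{e.EL}, and so it vanishes identically by the Harnack inequality. Thus $\nabla u$ has a constant direction. That direction is $q$, because $u-q\cdot x$ is bounded. The properties of $U$ follow from (ii). \qed

\subsection{Proof of Theorem \ref{t.reduction}}
Write $x=(\bar x,\hat x)\in\R^k\times\R^n$ with $n:=d-k$. After a rotation of $\hat x$, Theorem \ref{t.main} applies to every direction in $\{0\}\times\R^n$. So either $u$ is plane-like, or
\begin{equation}\label{e.fibres}
\osc_{\R^n}u(\bar x,\cdot)\le1\quad\text{for all }\bar x\in\R^k.
\end{equation}
Assume \eqref{e.fibres} and put $f(\bar x):=u(\bar x,0)$. Fix a ball $B\subset\R^k$, and let $v$ minimize the energy of $\bar F$ over $f+H^1_0(B)$. We regard $v$ also as a function of $x$.

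\emph{Step 1.} We show that for every positive integer $\rho$, the function $v$ minimizes $\J$ on $B\times(\R/\rho\Z)^n$ among functions with boundary data $f$. Let $w$ be a minimizer of this problem, and let $\tilde w$ be a translate of $w$ in $\hat x$. The energies of $\min\{w,\tilde w\}$ and $\max\{w,\tilde w\}$ add up to those of $w$ and $\tilde w$, so both are minimizers. By \ref{E4} and \ref{E2}, $w$ and $\tilde w$ are ordered. They have the same integral, so they are equal. Thus $w$ does not depend on $\hat x$, and its energy is at least that of $v$.

\emph{Step 2.} We show that $u\le v+4$ in $B\times\R^n$. Suppose not, and let $V:=v+2$. By \eqref{e.fibres},
\begin{equation}\label{e.cross}
u\le V-1\ \text{ on }\partial B\times\R^n,\qquad u\ge V+1\ \text{ on }\{\bar x_0\}\times\R^n
\end{equation}
for some $\bar x_0\in B$. Consider the cells $Q_j:=B\times(j+(0,1)^n)$, $j\in\Z^n$. We claim that there is $\mu>0$ such that, in every cell, the energy of $\min\{u,V\}$ can be lowered by $\mu$ without changing its boundary values.

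If this fails, then by \ref{E1} a sequence of translates $u(\bar x,\hat x+j)$ converges in $C^2_{loc}$ to a solution $u_\infty$ for which $\min\{u_\infty,V\}$ is a minimizer in $Q_0$. Here we use that the minima converge strongly in $H^1(Q_0)$. The function $u_\infty$ also satisfies \eqref{e.cross}. So $\min\{u_\infty,V\}$ is a solution that lies below $u_\infty$ and agrees with it for $\bar x$ near $\partial B$. By \ref{E2} the two coincide in $Q_0$, which contradicts \eqref{e.cross}. The claim follows.

Let $\Omega:=B\times(0,\rho)^n$ with $\rho$ a large integer. Choose a cutoff $\zeta(\hat x)$ with values in $[0,1]$, compact support in $(0,\rho)^n$ and $|\nabla\zeta|\le C$, and with $\zeta=1$ on $[1,\rho-1]^n$. The function $\max\{u-V,0\}$ is bounded and Lipschitz, and it vanishes for $\bar x$ near $\partial B$. Define
\[u_1:=u-\zeta\max\{u-V,0\},\qquad V_1:=V+\zeta\max\{u-V,0\}.\]
Where $\zeta=1$, these are the minimum and the maximum of $u$ and $V$. Therefore
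\[\J(u_1,\Omega)+\J(V_1,\Omega)\le\J(u,\Omega)+\J(V,\Omega)+C\rho^{n-1},\]
with $C$ independent of $\rho$. By Step 1 and periodicity in $u$, $\J(V,\Omega)\le\J(V_1,\Omega)$. By the claim and the minimality of $u$, $\J(u,\Omega)\le\J(u_1,\Omega)-\mu(\rho-2)^n$. Hence $\mu(\rho-2)^n\le C\rho^{n-1}$, which is false for large $\rho$.

\emph{Step 3.} The same argument gives $u\ge v-4$. In particular $|v-f|\le4$ in $B$. By \ref{E3}, the gradient of $v$ is bounded independently of $B$ at distance one from $\partial B$. Let $B$ increase to $\R^k$. By \ref{E1}, a subsequence of the functions $v$ converges in $C^2_{loc}$ to an entire minimizer of $\bar F$ with bounded gradient, which lies within distance $4$ of $u$.

Finally, if $k=1$, then every entire minimizer of $\bar F$ has no self-intersections and is plane-like, by Aubry--Mather theory \cite[Chapter 2]{Moser03}. So $u$ is plane-like. \qed

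\end{document}
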